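\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newtheorem*{OpenProblem}{Open Problem}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}

\title{On closed hyperbolic surfaces with spectral gap well above $1/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every sufficiently large genus $g$ there is a closed oriented hyperbolic surface whose first positive Laplace eigenvalue exceeds $1/4+g^{-2/5-\varepsilon}$. This margin is larger, by a power of $g$, than the scale $g^{-2/3}$ on which the gap of a random surface is expected to fluctuate.
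\end{abstract}

\maketitle

\section{Introduction}

The quantity
\[
\lambda_{\max}(g):=\sup_X\lambda_1(X),
\]
where $X$ runs over closed, connected, oriented hyperbolic surfaces of genus $g$ and $\lambda_1$ is the first positive Laplace eigenvalue, was studied by Huber \cite{Hu}, who showed that $\limsup\lambda_{\max}(g)\le1/4$. Buser \cite{Bu} conjectured that equality holds (see also \cite{BBD}), and Hide and Magee \cite{HM} proved this. Anantharaman and Monk \cite{AM} then showed that a Weil--Petersson random surface has $\lambda_1\ge1/4-o(1)$, and Hide, Macera, and Thomas \cite{HMT} improved the error to $O(g^{-c})$.

Very recently the value $1/4$ was crossed. It is shown in \cite{R} that for large $g$ more than $83\%$ of all surfaces satisfy $\lambda_1>1/4$. Random surfaces are not expected to go much further, however. The theorem of Huang, McKenzie, and Yau \cite{HMY} on regular graphs suggests that their gap differs from $1/4$ by an amount of order $g^{-2/3}$. In the other direction, Fortier Bourque and Petri \cite{FP} proved that $\lambda_{\max}(g)\le1/4+(\pi/\log g)^2$ for large $g$. This leaves the following problem.

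\begin{OpenProblem}
How large is $\lambda_{\max}(g)-1/4$? In particular, does it exceed the random matrix scale $g^{-2/3}$ by a power of $g$?
\end{OpenProblem}

We answer the second question affirmatively.

\begin{theorem}\label{main}
Let $\varepsilon>0$. For every sufficiently large $g$ there is a closed, connected, oriented hyperbolic surface $X$ of genus $g$ with
\[
\lambda_1(X)>\frac14+g^{-\frac25-\varepsilon}.
\]
\end{theorem}

We build $X$ from pieces with geodesic boundary, gluing one random pair of boundary curves at a time and following a scattering matrix. To keep this matrix finite above $1/4$ we add an artificial boundary energy, which we call the \emph{loan}. In a first stage the loan is passed on to the curves not yet glued. In a second stage it is removed, and its effect is cancelled by a bias in the choice of pairs. Building an expander step by step under the control of a resolvent is in the spirit of the barrier method \cite{BSS} and of the constructions of Ramanujan graphs in \cite{MSS,O}. We use no result from these papers or from \cite{R}.

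\begin{remarks}\
\begin{enumerate}
\item Theorem \ref{main} does not determine the order of $\lambda_{\max}(g)-1/4$, so the first question remains open.
\item The Plancherel measure assigns about $g^{2/5-3\varepsilon/2}$ eigenvalues to the interval above $1/4$ which the theorem clears.
\item The exponent comes from \eqref{bias}, which says that the bias is small enough to define a probability measure.
\end{enumerate}
\end{remarks}

Section \ref{prelim} contains the algebra of gluing and two martingale estimates. In Section \ref{proofs} we construct the pieces, analyze a single step, and then carry out the two stages.

\section{Preliminaries}\label{prelim}

Fix $0<\alpha\le1/200$. We then choose, in this order, a small $\beta>0$, an even integer $p\ge8/\beta$, and a small $\tau>0$. The number $n$ of boundary curves tends to infinity, and $r\le n^\tau$ Fourier modes are kept on each curve. Table \ref{par} lists the other parameters, with $k_1,k_2$ rounded to even integers.

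\begin{table}[h]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|c|c|c|c|}
\hline
$\nu$&$K$&$\Lambda$&$L$&$\eta$&$k_1$&$k_2$&$\eps$&$\theta$\\ \hline
$n^{-1/5-\alpha}$&$\nu n$&$n^{\alpha/100}$&$n^\beta$&$n^{-\alpha/8}$&$K/\Lambda$&$n^{0.45}$&$\nu^2n/k_1\sim\Lambda\nu$&$n^\alpha k_1^{-1/2}$\\ \hline
\end{tabular}\\[1mm]
\caption{Parameters of the construction. Note that $k_1\ge n^{0.79}$.}\label{par}
\end{table}

Constant factors $c,C$ may depend on $\alpha,\beta,p,\tau$. We write $A\lesssim B$ if $A/B$ is bounded by an absolute power of $L$. We write $A\prec B$, or $A=O_\prec(B)$, if $A/B$ is bounded by a power of $r\log n$ whose exponent does not depend on $\tau$. We take $\beta$ and $\tau$ so small that these two kinds of factors are below $\Lambda^{1/10}$ and $L^{1/100}$, respectively. The operator norm is $\|\cdot\|$, the Euclidean or Hilbert--Schmidt norm is $|\cdot|$, and $\|\cdot\|_3$ is the Schatten norm.

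Let $H\subset L^2(\mathbb R/\ell\mathbb Z)$ be the space of real trigonometric polynomials of degree at most $(r-1)/2$. Let $\pi_m$ be the projection onto the frequencies $\pm m$, and let $\cA$ be the span of the $\pi_m$, with the Hilbert--Schmidt inner product. A \emph{twist} is an operator $\sigma f(x)=f(x_0-x)$. If $x_0$ is uniform and $X$ is symmetric, then
\begin{equation}\label{twist}
\E\sigma=\pi_0,\qquad \E\,\sigma X\sigma=[X],
\end{equation}
where $[X]$ is the orthogonal projection of $X$ onto $\cA$.

Let $D$ be a set of $k$ \emph{ends}. Elements of $\cA$ act on $H^D$ at every end, and $\one\in H^D$ is the unit constant function at every end. A \emph{state} is a pair $(N,E)$ of a symmetric matrix $N$ on $H^D$ and a \emph{loan} $E\in\cA$, $\|E\|\le1/20$, such that
\[
N+h>0,\qquad h:=(1+E)(1-E)^{-1}.
\]
Its scattering matrix is
\begin{equation}\label{G}
G:=2(1-E)^{-1}(N+h)^{-1}(1-E)^{-1}-(1-E)^{-1}\ge-2.
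\end{equation}
Equivalently, $f^-=Gf^+$ for all $f$, where $f^-:=f-Nf$ and $f^+:=f+Nf+Ef^-$. We attach to a state the quantities
\[
\delta_a:=G_{aa},\quad R_a:=\tr(G^2)_{aa},\quad v:=G\one,\quad y:=\one-G(1+E)\one,\quad \bar y:=\one^Ty/k
\]
and the tensors $M_q(x_1,\dots,x_q):=\tr(x_1G\cdots x_qG)$ on $\cA$. We regard $\bar\delta:=M_1/k$ as an element of $\cA$, and $\cR:=M_2/k$ as the symmetric operator $x\mapsto\frac1k\sum_a[(GxG)_{aa}]$ on $\cA$.

For a pair of ends $e=\{i,j\}$ and a twist $\sigma$, put $U_e:=\left(\begin{smallmatrix}0&\sigma\\ \sigma&0\end{smallmatrix}\right)$. To \emph{glue} $e$ is to minimize the form $N$ over $f_e\in\ker(U_e-1)$, which gives a form $N'$ on $H^{D\setminus e}$. A \emph{complete gluing} is a sum $U=\bigoplus U_e$ over a perfect matching of $D$. It is \emph{good} if $N>0$ on $\ker(U-1)$.

\begin{lemma}\label{algebra}
Let $(N,E)$ be a state.

\emph{(a)} Suppose $t\in\cA$, $\|E+t\|\le1/20$, and $1+stG$ is invertible for $0\le s\le1$. Then $(N,E+t)$ is a state, with matrix $G(1+tG)^{-1}$ and vector $(1+Gt)^{-1}y$.

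\emph{(b)} Write $G=\left(\begin{smallmatrix}A&B\\B^T&G_{ee}\end{smallmatrix}\right)$ and suppose $\|G_{ee}\|\le1/20$. Then $(N',E)$ is a state, and
\[
G'=A+B\cT B^T,\qquad y'=y_{D\setminus e}+B\cT y_e,\qquad \cT:=\big((U_e+E)^{-1}-G_{ee}\big)^{-1}.
\]
A good gluing for $N'$ extends by $U_e$ to a good gluing for $N$.
\end{lemma}

\begin{proof}
Changing $E$ by $st$ replaces $f^+$ by $(1+stG)f^+$. Hence $N+h$ stays invertible, and therefore positive, and (a) follows. In (b), the Schur complement of $N+h$ on $e$ exceeds $3/2>h$ by \eqref{G}. So $N+h$ remains positive when $h$ is removed at $i$ and $j$, which proves the claims about positivity. The minimizer satisfies $U_ef_e=f_e$ and $U_e(Nf)_e=-(Nf)_e$, that is, $f^+_e=(U_e+E)f^-_e$. Eliminating $f_e^+$ gives $G'$. The formula for $y'$ follows from $U_e\one_e=\one_e$.
\end{proof}

\begin{lemma}\label{close}
A state with $E=0$ and $k$ even has a good gluing if $|1-\bar y||v|^2/k+C|G|^3/\sqrt k<1$, where $C$ is an absolute constant.
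\end{lemma}

\begin{proof}
Choose the matching and the twists uniformly. Each edge has probability $1/(k-1)$, and the indicators of two adjacent, respectively disjoint, edges have covariance $O(k^{-2})$, respectively $O(k^{-3})$. Hence $\E|GUG-vv^T/k|^2=O(|G|^4/k)$. Fix $U$ attaining at most this bound. Since $v^TUG=\one^TGUG$ and $\one^Tv=k(1-\bar y)$, the hypothesis gives $\|GUGUG\|<1$. Thus $U-sG$ is invertible for $0\le s\le1$, and $U-G$ has $kr/2$ positive eigenvalues. Now $U-G=(1+U)-2(N+1)^{-1}$. Congruence by $(N+1)^{1/2}$ shows that its positive index equals that of $N$ on $\ker(U-1)$.
\end{proof}

Our random processes are indexed by $k$, which drops by $2$ at each step, and $\Delta$ denotes the increment. Expectations are conditional on the past. ``With high probability'' means with probability $1-O(1/\log n)$, simultaneously for all $k$ up to and including a given stopping time.

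\begin{lemma}\label{gron}
Let $Z$ take values in a Euclidean space, with $|Z|\le w$ initially. Suppose $\E\Delta Z=(AZ+O(w))/k$ with $\langle Z,AZ\rangle\le0$, and $\E|\Delta Z|^2=O(w^2/k)$. Then $|Z|\prec w$ with high probability.
\end{lemma}

\begin{proof}
The nonnegative process $(w^2+|Z|^2)^{1/2}$ has drift at most $Cw/k$. Apply the maximal inequality.
\end{proof}

\begin{theorem}[Tropp \cite{T}]\label{tropp}
Let $Y$ be a martingale of $d\times d$ matrices starting at $0$. Suppose that $\|\Delta Y\|\le\rho$ and that $\sum\E\,\Delta Y\Delta Y^T$ and $\sum\E\,\Delta Y^T\Delta Y$ have norm at most $w^2$. Then $\mathbb P(\max\|Y\|\ge s)\le2d\exp\big(-s^2/(2w^2+2\rho s/3)\big)$.
\end{theorem}

\section{Proofs}\label{proofs}

\subsection{The pieces}

We first reduce Theorem \ref{main} to finding a good gluing.

\begin{lemma}\label{geom}
For large $g$ there are an even $n\in[g^{0.9},g]$, an odd $r\le n^\tau$, and a symmetric matrix $N$ on $H^n$ with the following properties.

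\emph{(a)} A good gluing for $N$ yields a closed, connected, oriented hyperbolic surface of genus $g$ with $\lambda_1>1/4+\nu^2$.

\emph{(b)} Let $\nu\le\mu\le L^6\nu$ and $d\in\{0,1\}$. There are $\kappa\in\cA$ and $u\in\mathbb R$ with $\|\kappa\|\prec\mu$ and $|u|\prec\mu^2$, and with $u\ge\mu^2$ if $d=0$, such that $\big((1-\kappa)N(1-\kappa),\,u\pi_0-d\nu^2\big)$ is a state satisfying
\[
-1+c\le G\le C,\quad |\delta_a|\prec\mu^2,\quad |M_1|\le n^{1/4},\quad \|\cR\|\le1-2\nu,\quad G\one=O_\prec(\mu)\one .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the surface.} Let $Q_1\in[g^{\tau/4},2g^{\tau/4})$ be a power of $2$, let $Q_2\in(Q_1,3Q_1)$ be a power of $3$, and put $\ell=360Q_1/\tau$ and $r=2Q_1^2+1$. For $Q\in\{Q_1,Q_2\}$ replace each triangle of the Farey tessellation by a right-angled hexagon with three alternate sides of length $b=\ell/Q$, and glue along the other sides. The result is a convex domain in the hyperbolic plane on which $\mathrm{PSL}_2(\mathbb Z)$ acts. Its boundary lines are indexed by the primitive vectors $\pm z\in\mathbb Z^2$. The quotient by $\Gamma(Q)$ has an even number of boundary geodesics, all of length $\ell$.

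The two quotients have Euler characteristics $-Q_1^3/16$ and $-2Q_2^3/27$, with greatest common divisor $2$. Hence some disjoint union $Y$ of copies of them has Euler characteristic $2-2g$. Let $n$ be the number of its boundary curves. These have collars of width at least $c$. As $b$ is large, every point of $Y$ is within distance $1$ of $\partial Y$. Poincar\'e's inequality along normal geodesics then shows that the Dirichlet spectrum of $Y$ exceeds $1$.

\emph{Step 2: the scattering matrix.} For $\lambda\le1/2$ let $\langle f,\mathsf D(\lambda)f\rangle$ be the minimum of $\int_Y(|\nabla F|^2-\lambda F^2)$ over extensions $F$ of $f$. Let $1/2\le s\le1$ and $\mathsf D_s=\mathsf D(s(1-s))$. On a funnel with Fermi coordinates $(x,\rho)$, the decaying solution of frequency $\xi=2\pi m/\ell$ is
\[
e^{i\xi x}(\cosh\rho)^{-s}\,{}_2F_1\big(\tfrac{s+i\xi}2,\tfrac{s-i\xi}2;s+\tfrac12;\cosh^{-2}\rho\big).
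\]
It vanishes nowhere, and the Dirichlet-to-Neumann operator of the funnel is the multiplier
\[
h_s(\xi)=2\big|\Gamma(\tfrac{s+1+i\xi}2)\big/\Gamma(\tfrac{s+i\xi}2)\big|^2\asymp1+|\xi|.
\]
The function $\varrho=\partial_s\log h_s$ is bounded, and $\varrho(0)\ge c$. It is positive for $s>1/2$, since $\partial_sh_s$ is $2s-1$ times the squared norm of the normalized solution. Put
\[
N_s=h_s^{-1/2}\mathsf D_sh_s^{-1/2},\qquad S=2(N_s+1)^{-1}-1 .
\]

The kernel of $(\mathsf D_s+h_s)^{-1}$ is the Green's function of the plane, summed over all boundary lines. The line through the base point contributes $(2h_s)^{-1}$, so $S$ comes from the other lines. At distance $\rho\ge c$ the Green's function and its derivatives, including those in $s$, are $O(e^{-\rho/3})$. There are $O(2^j)$ hexagons at combinatorial distance $j$ from a given one, and they are at distance at least $(j-1)b$. So the sum converges. Moreover, hexagons touching the lines $z,z'$ have $2^j\ge|\det(z,z')|$. Hence the pairs of lines with $|\det(z,z')|\ge Q-1$ contribute $O(Q^{-b/3})=O(n^{-10})$. This applies to any two distinct lifts of one boundary curve. By Schur's test,
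\begin{equation}\label{S}
\|S(1+|\xi|)^j\|\le C_j\quad(j\ge0),\qquad\|S_{aa}\|+\|\partial_sS_{aa}\|\le Cn^{-10}.
\end{equation}
By continuity from $s=1$ we have $N_s+1>0$. Extension into the collars gives $N_s\le C$. Thus $-1+c\le S\le C$. By \eqref{S}, compressing $S$ or $N_s-1$ to $H^n$ changes it by $O(n^{-10})$.

\emph{Step 3: the norm of $\cR$.} Take $s=1/2+r^2\mu$, and let $\cR$ be formed from the compression of $S$. Let $f$ be a unit vector of frequency $m$ at the end $a$, and let $F$ be the minimizing extension of $h_s^{-1/2}(1+S)f$. Differentiating $\langle f,(\mathsf D_s+h_s)^{-1}f\rangle=\langle f,(1+S_{aa})f\rangle/2h_s(\xi)$ in $s$ gives
\[
\varrho(\xi)-\langle Sf,\varrho Sf\rangle=(2s-1)\|F\|^2+O(n^{-10}).
\]
Here $\|F\|\le C$. On the curve $a$, the $f$-coefficient of $F$ is asymptotic to $h_s(\xi)^{-1/2}$ and its normal derivative is $O(h_s(\xi)^{1/2})$. The differential equation in the collar therefore gives $\|F\|^2\ge c(1+|\xi|)^{-2}\ge c/r$. Averaging over $a$ and $f$, we find
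\begin{equation}\label{flux}
cr\mu\le\varrho-\cR\varrho\le Cr^2\mu\quad\text{in }\cA.
\end{equation}
In the basis $\pi_m/|\pi_m|$ the matrix $\cR$ is symmetric with nonnegative entries. So $\|\cR\|\le1-cr\mu$.

\emph{Step 4: the constant mode.} We claim that the map $(\kappa',u)\mapsto(1-\cR)\kappa'-u\cR\pi_0$ has a right inverse of norm $O(\ell^6)$.

Two adjacent curves are joined by one arc with $|\det|=1$, and all other arcs between them have $|\det|\ge Q-1$. Using the type of piece which carries at least half of the curves, we get $\cR_{mm'}\ge c\ell^{-2}|J(\xi,\xi')|^2-O(n^{-10})$. Here $J$ is the Fourier transform of the Green's function on two adjacent lines. It is continuous in $(s,b,\xi,\xi')$ and analytic in $\xi'$. For each $\xi$ it is not identically zero, because the funnel solution vanishes nowhere. Summing over $0\le\xi'\le1$ gives $(\cR^2)_{0m}\ge c\ell^{-3}$ for $\xi\le\Xi$, for any fixed $\Xi$. By \eqref{S} we may fix $\Xi$ so that the rows of $\cR$ with $\xi>\Xi$ form a matrix of norm at most $1/2$.

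Suppose that the adjoint map sends a unit vector $x$ to a vector of norm $\gamma\le1/4$. Then $|x_0|\le2\gamma$, and the part of $x$ with $\xi\le\Xi$ has norm at least $1/4$. The vector $x'$ with entries $|x_m|$ satisfies $\langle x',\cR x'\rangle\ge1-\gamma$, so $|(1-\cR)x'|\le\sqrt{2\gamma}$. Therefore $c\ell^{-3}\le(\cR^2x')_0\le C\sqrt\gamma$, and the claim follows.

\emph{Step 5: conclusion.} Let $N^0$ be the compression of $N_{1/2}-C\nu^2$ to $H^n$. If $C$ is large, then
\[
h_{1/2}^{-1/2}\,\mathsf D(\tfrac14+\nu^2)\,h_{1/2}^{-1/2}\ge N^0\oplus\tfrac12 .
\]
Let $N$ be the compression of $N^0$ to $\one^\perp$, extended by $N\one=\one$. A complete gluing defines a closed oriented surface of Euler characteristic $2-2g$. If the gluing is good, then $\int(|\nabla F|^2-(1/4+\nu^2)F^2)>0$ for all $F\ne0$ with $\int_{\partial Y}F=0$. So only one eigenvalue is at most $1/4+\nu^2$, which proves (a).

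Congruence by $(h_{1/2}/h_s)^{1/2}=1+O(r^2\mu)$ turns $N^0$ into the compression of $N_s$ minus a matrix between $0$ and $Cr^4\mu^2$. The resulting scattering matrix has mean diagonal $\bar\delta^0=O_\prec(\mu^2)$, which is nonnegative up to $O_\prec(\mu^4)$. Its constant mode is at least $cr^4\mu^2$, by testing $\mathsf D_{1/2}$ with the function $F$ of Step 3. A further congruence by $1-\kappa'$ and a loan $E$ change the scattering matrix by $\kappa'-S\kappa'S-SES$ to first order. Using Step 4, solve
\[
\bar\delta^0+(1-\cR)\kappa'-\cR(u\pi_0-d\nu^2)=0,\qquad |\kappa'|+|u|\prec\mu^2 .
\]
If $d=0$, pairing this with $\varrho$ and using \eqref{flux} gives $u\ge\mu^2$. We now have $|M_1|\prec n\mu^4$. Finally, passing from $N^0$ to $N$ changes $G$ by a bounded matrix of rank two. Its blocks are $O_\prec(1/n)$, as each piece has $O(r)$ ends. This proves (b).
\end{proof}

\subsection{One step}\label{step}

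A step first changes the loan by some $t\in\cA$ with $\|t\|\|G\|\le n^{-0.6}$, and then glues a random pair $e=\{i,j\}$ with an independent uniform twist. We expand both operations around the intermediate matrix, which we call $G$. The first operation enters through its linear term $-GtG$. Its remainder is smaller by a factor $n^{-0.6}$ and is covered by the error terms below.

Call a pair \emph{admissible} if $|G_{ij}|\le n^{-\alpha/2}$ and $|G_{ai}||G_{aj}|\le n^{-\alpha/2}$ for all $a$. We choose an admissible pair with probability proportional to $1-\omega_{ij}$, where $\omega$ is symmetric and $|\omega_{ij}|\le n^{-\alpha}$. If several states are glued together, admissibility is required for each. If all $R_a\le L$, then by Markov's inequality each $i$ has $\lesssim n^\alpha$ inadmissible partners. So the law of $(i,j)$ is at most twice the uniform law, and each end is used with probability $(2+O(n^{-\alpha}))/k$.

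Extend $\cT$ by zero to $H^D$, and regard $\omega$ as an operator on the constant modes. Define $\cE$ by
\begin{equation}\label{mean}
\frac k2(\E\cT-t)=\frac{c_k}k\one\one^T+\cE ,
\end{equation}
where $c_k=1+O(n^{-\alpha})$ is the normalizing constant of the law of the pair.

\emph{Test functions.} Gluing transports a quantity at $j$ to an end $a$ by means of $W=G_{ai}\sigma$. Let $\mathsf m_k$ be $1/k$ times the sum of the laws of $G_{ab}\sigma$ over $a\ne b$. Put $\iota=\alpha/4$. We use the following functions $\varphi$ and actions:
\begin{itemize}
\item $\varphi(s)=s^2,s^4,s^p$ on tuples of symmetric matrices, with $W\cdot x=WxW^T$;
\item $\varphi(s)=s^p$ on $H$, with $W\cdot x=Wx$;
\item $\varphi_*(s)=\theta^2(s/\theta)^p(1+s/\theta)^{2+\iota-p}$ on matrices, with $W\cdot x=Wx$ or $xW^T$.
\end{itemize}
Fix one state from Lemma \ref{geom}. Since $G\ge-1+c$ and the $\delta_a$ are small, $\|G_{ab}\|\le1-c/2$. By \eqref{twist}, the $l$-fold convolution of $\mathsf m_n$ satisfies $\int|W|^2d\mathsf m_n^{*l}\le\langle1,\cR^l1\rangle\le r$. So with $\gamma=(1-c/2)^{\iota/2}$ the function
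\[
\phi(x):=\sum_{l\ge0}\gamma^{-l}\int\varphi(|W\cdot x|)\,d\mathsf m_n^{*l}(W)
\]
satisfies $\varphi(|x|)\le\phi(x)\prec\varphi(|x|)$ and $\int\phi(W\cdot x)\,d\mathsf m_n\le\gamma\phi(x)$. For $\varphi_*$ we apply this averaging once on each side.

\emph{Standing conditions.} Put
\[
m_k:=\sqrt K\min(1,k/K)\le\sqrt k,\qquad\chi^2:=n^{-\alpha}m_k/k .
\]
We shall stop the process as soon as one of the following fails.
\begin{itemize}
\item[(S1)] $R_a\le L$ and $\sum R_a^2\le L^{1/2}k$.
\item[(S2)] $\sum|\delta_a|^2\le k\chi^2$ and $\sum|\delta_a|^4\le\eta^4$.
\item[(S3)] $|y_a|\le n^{1/5}$, $|y|^2\le Lk$, and $|1-\bar y|\le1/2$.
\item[(S4)] $\int\phi(W\cdot x)\,d\mathsf m_k\le\gamma_k\phi(x)$ for all $\phi,x$, where $\gamma_k$ is a given sequence with $\sum\gamma_k/k\le C$.
\item[(S5)] $\|\cR\|\le1$, $\|G\|^2\le k/\Lambda$, $\|G\cE\|\prec1/L$, and $\|E\|+k\|t\|+\|\cE\|\lesssim n^{-\alpha/2}\chi$.
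\end{itemize}
Under these conditions $\|G_{ab}\|\le3$, both $G_{ee}$ and $\cT-U_e$ are $O(\eta)$, and both have mean square $\lesssim\chi^2$. In particular Lemma \ref{algebra} applies. With $\chi_a=|\delta_a|+\|E\|$, the Neumann series for $\cT$ gives
\begin{equation}\label{pivot}
\cT_{ij}=\sigma+O(|G_{ij}|+\chi_i\chi_j),\qquad\cT_{ii}=E+\sigma\delta_j\sigma+O(\chi_j|G_{ij}|+\chi_j^2).
\end{equation}
Averaging with \eqref{twist}, we obtain
\begin{equation}\label{kernel}
\begin{gathered}
\cE=\bar\delta+\cE_1+\cE_2,\qquad\cE_2:=E-\tfrac k2t-\tfrac1k\omega,\\
\|\cE_1\|\lesssim k^{-1/2}+(\chi+\|\omega\|/k)\max|\omega_{ij}|+n^\alpha\|\omega\|/k^2 .
\end{gathered}
\end{equation}
If $\omega=0$, the diagonal blocks of $\cE_1$ are $\lesssim\chi^2$ and the rest has Hilbert--Schmidt norm $\lesssim n^\alpha k^{-1/2}$. These statements do not use the assumptions on $\cE$ in (S5).

\begin{lemma}\label{local}
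Let each end carry a quantity $x_a$, with increment
\[
z_a=G_{ai}\sigma\cdot x_j+G_{aj}\sigma\cdot x_i+\zeta_a\quad(a\notin e),\qquad z_a=\zeta_a=0\quad(a\in e).
\]
Put $\Psi=\sum\phi(x_a)$, and let $b_k$ be numbers with $b_{k-2}\ge(1-2/k)b_k$. Assume that, while \emph{(S1)--(S5)} hold, there are $B_a$ such that
\begin{enumerate}
\item $k\E z_a=u_a+O_\prec(B_a)$, where $\phi'(x_a)u_a\le0$;
\item $k\E|z_a|^2\prec B_a^2$, unless $\varphi(s)=s^2$;
\item $\sum\varphi(B_a)+k\sum\E\varphi(|\zeta_a|)\prec b_k+\Psi/L$.
\end{enumerate}
If $\Psi\prec b_k$ initially, then $\Psi\prec b_k$ with high probability. The same holds for quantities indexed by pairs of distinct ends and transported at either end.
\end{lemma}

\begin{proof}
Taylor's formula for $\varphi$, applied inside the definition of $\phi$, gives
\[
\phi(x+z)\le\phi(x)+\phi'(x)z+C\phi(z)+O_\prec\big(\varphi(|x|)|z|^2/|x|^2\big).
\]
The last term is absent if $\varphi(s)=s^2$. For $l=1,2$ and $\Gamma\ge1$ we have $\varphi(s)(B/s)^l\le\varphi(s)/\Gamma+\varphi(\Gamma B)$, and we take $\Gamma$ to be a large power of $r\log n$. By (S4) the transported terms contribute at most $C\gamma_k\Psi/k$. Allowing for the deletion of $e$, we get
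\[
\E\Delta\Psi\le\frac1k\Big(-2+C\gamma_k+\frac C{\log n}\Big)\Psi+O_\prec(b_k/k).
\]
Apply the maximal inequality to $\Psi/b_k$.
\end{proof}

\begin{lemma}\label{persist}
If the bounds
\begin{equation}\label{T}
\begin{gathered}
\sum R_a^2\prec k,\qquad\sum R_a^p\prec nL^{3p/4},\qquad\sum|\delta_a|^2\lesssim n^{-2\alpha}m_k,\\
\sum|\delta_a|^4\lesssim n^{-\alpha},\qquad|y_a|\lesssim\eta n^{1/5},\qquad|1-\bar y|\lesssim\eta
\end{gathered}
\end{equation}
hold initially, then with high probability they hold until the process is stopped. Moreover, for some $c'>0$ and all $x\in\cA$ with $\|x\|\le1$,
\begin{equation}\label{y2}
\E\Delta(y^Txy)=\tfrac2k\big(y^T(\cR x-x)y-c'y^Txy+O_\prec(k)\big).
\end{equation}
\end{lemma}

Note that \eqref{T} improves on all of (S1)--(S3) except the bound for $|y|^2$.

\begin{proof}
\emph{Rows.} Let $X_a(x)=(GxG)_{aa}$, a linear function of $x\in\cA$ whose norm is comparable to $R_a$ in the sense of $\prec$. By Lemma \ref{algebra} its increment is
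\[
2\operatorname{Sym}\big(G(\cT-t)GxG\big)_{aa}+G_{ae}\big(U_e(GxG)_{ee}U_e-x\big)G_{ea}+O\big(L^C\eta|G_{ae}|^2+n^{-1}\big).
\]
This expression is $\lesssim\eta$ when $a\in e$. By \eqref{mean}, the first term has mean
\[
O_\prec\big(k^{-2}|v_a||v|L^{1/2}+k^{-1}L\|G\cE\|\big)=O_\prec(1/k).
\]
Also $\E|(GxG)_{ij}|^2\lesssim1/\Lambda$. Hence $k\E z_a=2X_a(\cR x-x)+O_\prec(1)$, and (1) holds because $\|\cR\|\le1$. The remainder satisfies
\[
|\zeta_a|\prec|G_{ai}||(GxG)_{ja}|+|G_{aj}||(GxG)_{ia}|+|G_{ae}|+n^{-1/2}.
\]
We have $|(GxG)_{ja}|^2\le R_jR_a$ and $\sum_j|(GxG)_{ja}|^2\le\|G\|^2R_a$. So for $q=2,p$,
\[
k\sum_a\E|\zeta_a|^q\prec k+\frac{L\|G\|^2}k\sum_aR_a^{q-1}\prec k+\Psi/L .
\]
Finally $k\E|z_a|^2\prec L^{3/2}$ by (S1). Apply Lemma \ref{local} with $B_a=1$ for $q=2$ and with $B_a=L^{3/4}$ for $q=p$.

\emph{Diagonal blocks.} The increment of $\delta_a$ is $(G(\cT-t)G)_{aa}$. By \eqref{pivot},
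\[
|\zeta_a|\prec|G_{ai}||G_{aj}|+|G_{ae}|^2(\|E\|+\eta|\delta_i|+\eta|\delta_j|)+L\|t\| .
\]
Moreover
\[
k|\E z_a|\lesssim\|\cE\|+|v_a|^2/k+k^{-1/2}+\chi|\delta_a|^2,\qquad k\E|z_a|^2\lesssim\chi^2,
\]
where the last two terms of the first bound account for the event $a\in e$. We have $k\sum\E|G_{ai}|^2|G_{aj}|^2\lesssim1$, and admissibility gains a factor $n^{-\alpha}$ for fourth powers. By (S3) and $k\ge k_2$, both $\sum|v_a|^4/k^2$ and $\sum|v_a|^8/k^4$ are $\lesssim n^{-1/20}$. Lemma \ref{local} with $\varphi=s^2$ and $\varphi=s^4$ gives the two bounds.

\emph{The vector $y$.} Its increment is $G(\cT-t)y$, with mean $\frac2k(c_k\bar yv+G\cE y)$. Here $v$ is a multiple of $\one-y$ by a scalar close to $1$, and $|(G\cE y)_a|\lesssim\sqrt k\|\cE\|\lesssim\eta n^{1/5}$. Also $|\zeta_a|\lesssim\eta|G_{ae}||y_e|+\sqrt k\|t\|$. So Lemma \ref{local} applies with $\varphi=s^p$ and $B_a\lesssim\eta n^{1/5}$. Next, gluing changes $\one^Ty$ by $\one^TB\cT y_e-\one_e^Ty_e$. Hence
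\[
\E\Delta\bar y=\tfrac2k\big(\bar y(1-\bar y)+O(L^C\eta)\big),\qquad\E|\Delta\bar y|^2\lesssim n^{2/5}/k^2,
\]
and Lemma \ref{gron} applies to $1-\bar y$. Finally, gluing changes $y^Txy$ by
\[
2y^TxG\cT y+y_e^T\big(U_e(GxG)_{ee}U_e-x\big)y_e+O(L^C\eta|y_e|^2).
\]
Together with \eqref{mean} this gives \eqref{y2}.
\end{proof}

\subsection{The first stage}

Take the three states of Lemma \ref{geom} with
\[
(\mu,d)=(\nu,1),\quad(L^3\nu,0),\quad(L^6\nu,0),
\]
and call their matrices $G_0,G_1,G_2$. Initially these differ by $\lesssim\nu$ in norm. We glue the same pairs in all three, with $\omega=0$, until $k_1$ ends remain. Before each gluing the loans are multiplied by $k/(k-2)$, so that $\cE_2=0$ in \eqref{kernel}.

\begin{lemma}\label{first}
With high probability all three states reach $k=k_1$, where they satisfy \eqref{T} and
\[
|y|^2\prec k,\qquad|G|^2\prec k/\Lambda,\qquad|\bar\delta|\le k^{-1/2}.
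\]
Moreover, the blocks of $G_1-G_2$ of norm greater than $\theta$ have total squared norm at most $\sqrt K$.
\end{lemma}

\begin{proof}
Put $T=n^{0.36}$ and $\gamma_k=\frac{1+\gamma}2(k/n)^{c_0}$, where $c_0=\min(\alpha,1-\gamma)/10$. We stop when one of (S1)--(S4) or
\begin{equation}\label{stop1}
|\bar\delta|\le k^{-1/2},\qquad\|\cR\|\le\frac k{k+K},\qquad\|G\|_3\le T
\end{equation}
fails. Until then $\|\cE\|\lesssim k^{-1/2}$ and $\|E\|\lesssim\nu K/k$, so (S5) holds and Lemma \ref{persist} applies. It remains to improve the other stopping conditions.

\emph{The norm of $y$.} We have $\E|\Delta(y^Txy)|^2\lesssim T^2(1+n^{2/5}\chi^2)+n^{2/5}\le n^{0.74}$. By \eqref{y2} and Lemma \ref{gron}, applied to $x\mapsto y^Txy/k$, we get $|y|^2\prec k$.

\emph{The traces.} In the notation of Lemma \ref{algebra}, gluing changes $M_1,M_2,M_3$ by
\begin{gather*}
\tr(\cT B^Tx_1B)-\tr(x_1G_{ee}),\\
2\tr(\cT B^Tx_1Ax_2B)+\tr(\cT B^Tx_1B\cT B^Tx_2B)-\tr(x_1B^Tx_2B+x_2B^Tx_1B)+O(|G_{ee}|^2),\\
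\sum_{\rm cyclic}\Big(\tr(\cT B^Tx_1Ax_2Ax_3B)+\tr\big(B^Tx_1Ax_2B(\cT B^Tx_3B\cT-x_3)\big)\Big)+O_\prec(L^3).
\end{gather*}
Replace each word $B^Tx_1A\cdots B$ by $(Gx_1G\cdots G)_{ee}$. Every term of the difference contains a factor $G_{ee}$, and the $e$-block of a word with $l\ge2$ letters $G$ is $\lesssim T^{l-2}$.

In the first term of each line we use \eqref{mean}. The part $\one\one^T/k$ contributes $\lesssim T^{q-1}$, and $\cE$ contributes $\lesssim k^{-1/2}T^{q+1}$ when $q\ge2$. When $q=1$, the part $\bar\delta$ gives $\cR M_1$ and $\cE_1$ gives $\lesssim k\chi^2+n^\alpha k^{-1/2}T^2$. In the other terms we replace $\cT$ by $U_e$ and use \eqref{twist}, noting that the $(i,j)$-block of a word with $l\ge2$ letters has mean square $\lesssim T^{2l}/k^2$. We obtain
\begin{align*}
\tfrac k2\E\Delta M_1&=(\cR-1)M_1+u_1,&|u_1|&\lesssim k\chi^2+n^\alpha k^{-1/2}T^2,\\
\tfrac k2\E\Delta M_2&=k(\cR^2-2\cR)+u_2,&|u_2|&\lesssim k\chi+k^{-1/2}T^3,\\
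\tfrac k2\E\Delta M_3&=\textstyle\sum_{l=1}^3(\cR-1)_lM_3+u_3,&|u_3|&\lesssim k\chi T+k^{-1/2}T^4+k,
\end{align*}
where $(\cR-1)_l$ acts on the $l$th argument. The same bounds give
\[
k\E|\Delta M_q|^2\lesssim T^{2q+2}/k+k\chi^2T^{2q-2}+(q-1)kT^{2q-4}.
\]

Let $\cR^*=k\cR_n(n-(n-k)\cR_n)^{-1}$, where $\cR_n$ is the initial value of $\cR$. Then $\partial_k(k\cR^*)=2\cR^*-\cR^{*2}$ and $\|\cR^*\|\le k/(k+2K)$. The matrix $Z=M_2-k\cR^*$ has drift $\frac2k(\cR Z+Z\cR^*-2Z+u_2+O_\prec(1))$. Since $k\ge n^{0.79}$ and $k\chi\le n^{0.7}$, Lemma \ref{gron} yields
\[
|M_1|\prec n^{-\alpha/2}\sqrt K,\qquad|Z|\prec n^{0.71},\qquad|M_3|\prec n^{1.07}.
\]
As $G\ge-2$, we have $\|G\|_3^3\le\tr G^3+16kr$. Thus all of \eqref{stop1} is improved.

\emph{Condition \emph{(S4)}.} Fix $\phi$ and $x\ne0$, and put $\psi(W)=\E_\sigma\phi(W\sigma\cdot x)/\phi(x)$ and $\Phi=\frac1k\sum_{a\ne b}\psi(G_{ab})$. On bounded sets $|\psi^{(l)}(W)|\prec|W|^{2+\iota-l}$ for $l\le2$. Hence $\Phi\le\gamma+o(1)$ initially for all three states, and
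\[
\psi(W+z)=\psi(W)+\psi'(W)z+\psi(z)+O_\prec(|W|^\iota|z|^2).
\]
The increment of $G_{ab}$ is $G_{ai}\sigma G_{jb}+G_{aj}\sigma G_{ib}$, up to a matrix of Hilbert--Schmidt norm $\lesssim\eta$. For $0\le l\le2$, H\"older's inequality gives $\sum_b|G_{ab}|^l\lesssim k^{1-l/2}$. We use this, together with \eqref{mean} for the linear term. After summation over $a,b$, it shows that the linear term, the remainder, and the interaction of the two products all have mean $\lesssim k^{-\iota/2}+\eta$. Up to the same error, each of the two products contributes $\int\phi(W\cdot x)\,d\mathsf m_k^{*2}/\phi(x)\le\gamma_k\Phi$, and the deleted entries contribute $-4\Phi$. Therefore
\[
\E\Delta\Phi\le\tfrac2k\big((\gamma_k-1)\Phi+n^{-\alpha/12}\big).
\]
In particular $\Phi-\gamma_k$ has negative drift whenever $\Phi\ge\gamma_k/2$. By Schur's test $|\Delta\Phi|\lesssim k^{-(1+\iota)/2}$, while $\gamma_k\ge n^{-\alpha/40}$. By Azuma's inequality, $\Phi$ comes within $n^{-\alpha}$ of $\gamma_k$ with probability at most $\exp(-n^{\alpha/10})$. As $x$ varies, the functions $\psi$ have an $n^{-3}$-net of size $\exp(O_\prec(1))$. So (S4) persists.

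\emph{Large entries.} Apply Lemma \ref{local} with $\varphi_*$ to $x_{ab}=(G_1-G_2)_{ab}$. The transported terms are $x_{ai}\sigma(G_1)_{jb}+(G_2)_{ai}\sigma x_{jb}$ and the same with $i,j$ exchanged. The remainder satisfies $\sum\E|\zeta_{ab}|^2\lesssim\chi^2$. By \eqref{mean} and \eqref{pivot}, conditions (1) and (2) hold with $u_{ab}=0$ and
\[
B_{ab}=n^{-\alpha/3}\theta+L^C\chi\sum_{G=G_1,G_2}\Big(|G_{ab}|^2+\sum_{a'}|G_{aa'}|^2|G_{a'b}|^2\Big)^{1/2},
\]
because $L^C(k^{-1/2}+n^{2/5}/k)\le n^{-\alpha/3}\theta$. Now $k^2\varphi_*(n^{-\alpha/3}\theta)\le1$, and $\varphi_*(s)\lesssim n^{\alpha/10}s^2$ for $s\lesssim1$. Initially $\sum|x_{ab}|^2\lesssim n\nu^2$. We conclude that
\[
\sum_{a\ne b}\varphi_*(|x_{ab}|)\lesssim n^{\alpha/10}(k\nu^2+n^{-\alpha}m_k).
\]
At $k=k_1$ this is $o(\sqrt K)$, and $\varphi_*(s)\ge cs^2$ for $s\ge\theta$. The diagonal blocks are covered by \eqref{T}.
\end{proof}

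Fix such an outcome, and let $N$ now denote the glued form on the remaining $k_1$ ends. The three loans are $\eps_0\pi_0-\eps$, $\eps_1\pi_0$, and $\eps_2\pi_0$, where
\[
|\eps_0|\prec\eps,\qquad L^6\eps\le\eps_1\prec L^6\eps,\qquad L^{12}\eps\le\eps_2\lesssim\eps .
\]
Raise the loan of the first state to $\eps_0\pi_0$. By Lemma \ref{algebra}(a) its matrix becomes
\[
G^\circ:=G_0(1+\eps G_0)^{-1},\qquad\|G^\circ\|\le1/\eps .
\]
This at most doubles $R_a$ and $|y|$. It changes $\delta_a$ by at most $2\eps R_a$, $y_a$ by $\lesssim\eps\sqrt{k_1}$, and $\bar y$ by $\lesssim\eps$. So \eqref{T} still holds, and $|\bar\delta|\prec\eps/\Lambda$.

The other two states serve only to construct a matrix with small entries which acts like $\pi_0$ wherever $G^\circ$ is large.

\begin{lemma}\label{P}
There is a symmetric matrix $P$ on the constant modes with
\[
\|P\|\le C,\qquad|P_{ab}|\lesssim\eps\theta,\qquad\|G^\circ(\pi_0-P)\|\le L^{-2}/\eps .
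\]
\end{lemma}

\begin{proof}
Congruence by an element of $\cA$ commutes with gluing. After undoing it, a state with loan $E$ says that $N+\tilde h>0$ for some $\tilde h=1+2E+O(L^C\nu)$ in $\cA$. Recall that $\nu\sim\eps/\Lambda$. The state $G_0$ therefore gives $N+1+2\eps_0\pi_0\ge3\eps/2$.

Let $\Theta^\circ,\Theta_1,\Theta_2$ be the matrices $2(N+\tilde h)^{-1}$ belonging to $G^\circ,G_1,G_2$. It follows that $0<\Theta^\circ\le2/\eps$ and $0<\Theta_l\le2(\eps+\eps_l\pi_0)^{-1}$. Hence
\[
\|\Theta_1\pi_0\|\le2L^{-3}/\eps,\qquad\|\pi_0\Theta_l\pi_0\|\le2/\eps_l .
\]
By \eqref{G}, each $\Theta$ differs from the corresponding $G$ by $\lesssim1$ in norm. The resolvent identity gives
\[
\Theta^\circ\big(\pi_0-(\eps_1-\eps_0)\pi_0\Theta_1\pi_0\big)=\Theta_1\pi_0+O\big(L^C/(\Lambda\eps)\big).
\]
Thus $P'=(\eps_1-\eps_0)\pi_0(G_1-G_2)\pi_0$ satisfies $\|P'\|\le C$ and $\|G^\circ(\pi_0-P')\|\prec L^{-3}/\eps$. Obtain $P$ by deleting the entries with $|(G_1-G_2)_{ab}|>\theta$. By Lemma \ref{first}, $|P-P'|\le2\eps_1K^{1/4}\le n^{-\alpha}$.
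\end{proof}

\subsection{Proof of Theorem \ref{main}}

It remains to remove the loan and glue the last ends.

\begin{proof}
We continue from the single state $G^\circ$ until $k_2$ ends remain. During the first $\lfloor k_1/4\rfloor$ steps we bring the loan linearly to zero. In each of these steps $E-\frac k2t=\vartheta\pi_0$ with $|\vartheta|\prec\eps$, and we take $\omega_{ij}=\vartheta k_1P_{ij}$. This is allowed, since
\begin{equation}\label{bias}
|\omega_{ij}|\lesssim\eps^2k_1\theta\asymp n^\alpha\Lambda^{3/2}(n\nu^5)^{1/2}=\Lambda^{3/2}n^{-3\alpha/2}.
\end{equation}
Thus $\cE_2=\vartheta(\pi_0-\frac{k_1}kP_{DD})$. Afterwards $E$, $t$, $\omega$, and $\cE_2$ are zero.

Let $\bar G$ be the matrix on all $k_1$ ends obtained from $G$ by freezing each block when one of its ends is glued. Let $Y=\frac{k_1}kG^\circ1_DP$, where $1_D$ is the projection onto the current ends. We stop when one of (S1)--(S3) or
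\begin{equation}\label{stop2}
|G|^2\le\frac{Lk^2}K,\qquad|\bar\delta|\le\frac\eps{\Lambda^{1/3}},\qquad\|\bar G-G^\circ\|\le\frac1{L\eps},\qquad\|Y-G^\circ P\|\le\frac1{L^2\eps}
\end{equation}
fails, the last condition being imposed only while the loan is being removed.

Until then, Lemma \ref{P} and \eqref{kernel} give
\begin{equation}\label{cancel}
\|G^\circ_{DD}\cE_2\|\prec L^{-2},\qquad\|\cE_2\|\prec\eps,\qquad\|\cE_1\|\lesssim\nu,\qquad\|G\|\le2/\eps .
\end{equation}
So (S5) holds. So does (S4), with $\gamma_k=\Lambda^{-1/2}$, because $|G|^2\lesssim k/\Lambda$. Lemma \ref{persist} therefore applies, and \eqref{y2} with $x=1$ gives $|y|^2\prec k$ by the maximal inequality. We now improve the four conditions in \eqref{stop2}.

\emph{First condition.} We use the formula for $\Delta M_2$ with $x_1=x_2=1$. Its first term has mean $\frac1kO_\prec(|G|^2/L+L|G|)$. Its second term is at most $O_\prec(R_iR_j+\eta^2L(R_i+R_j))$. Hence
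\[
\E\Delta|G|^2\le\tfrac1k\big(-4+O_\prec(1/L)\big)|G|^2+\tfrac1kO_\prec(m_k).
\]
Since $m_k\le k^2/K$, the maximal inequality gives $|G|^2\prec k^2/K$.

\emph{Second condition.} The formula for $\Delta M_1$ gives
\[
k|\E\Delta\bar\delta|\lesssim\|\cE\||G|^2/k+\chi^2+n^{-\alpha}\chi\lesssim\eps/\Lambda,\qquad\E|\Delta\bar\delta|^2\lesssim k^{-2}.
\]
As $\eps^2k\ge n^{0.04}$, Lemma \ref{gron} gives $|\bar\delta|\prec\eps\Lambda^{-1/2}$.

\emph{Third condition.} By \eqref{mean},
\[
k\|\E\Delta\bar G\|\le C\big(|v|^2/k+\|G\cE G\|+\eta/\eps\big),
\]
where the last term accounts for the frozen rows. Write $G=G^\circ_{DD}+O(1/(L\eps))$ in both factors of $G\cE_2G$. Then \eqref{cancel} shows that the right side is $\prec L^{-2}/\eps$. The increments have norm $O(L)$. Since $\cT B^TB\cT\le C\operatorname{diag}(R_j,R_i)+C\eta^2L$ and $\E(R_j\mid i)\lesssim1/\Lambda$, we have $\|\E(\Delta\bar G)^2\|\lesssim1/(k\Lambda\eps^2)$. Theorem \ref{tropp} gives $\|\bar G-G^\circ\|\prec L^{-2}/\eps$.

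\emph{Fourth condition.} Each end is used with probability $(2+O(n^{-\alpha}))/k$, so $\|\E\Delta Y\|\le Cn^{-\alpha}/(k\eps)$. The rows of $P$ have norm $\lesssim n^\alpha\eps$. Hence the increments of $Y$ are $\lesssim1$ and both quadratic variations are $\lesssim n^{2\alpha}$. Theorem \ref{tropp} gives $\|Y-G^\circ P\|\prec n^{-\alpha}/\eps$.

With high probability we therefore reach $k=k_2$. At that point
\[
E=0,\qquad|G|\prec k_2/\sqrt K\le n^{0.06},\qquad|1-\bar y|\lesssim\eta,\qquad|v|^2\prec k_2 .
\]
Lemma \ref{close} supplies a good gluing of the remaining ends. By Lemma \ref{algebra}(b) it extends to a good gluing of all $n$ ends. Lemma \ref{geom}(a) then gives a surface of genus $g$ with
\[
\lambda_1>\tfrac14+n^{-2/5-2\alpha}\ge\tfrac14+g^{-2/5-2\alpha}.
\]
Taking $\alpha\le\varepsilon/2$ completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AM} N. Anantharaman and L. Monk, \emph{Spectral gap of random hyperbolic surfaces}, arXiv:2403.12576.
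\bibitem{BSS} J. Batson, D. Spielman, and N. Srivastava, \emph{Twice-Ramanujan sparsifiers}, SIAM J. Comput. \textbf{41} (2012).
\bibitem{Bu} P. Buser, \emph{On the bipartition of graphs}, Discrete Appl. Math. \textbf{9} (1984).
\bibitem{BBD} P. Buser, M. Burger, and J. Dodziuk, \emph{Riemann surfaces of large genus and large $\lambda_1$}, Geometry and Analysis on Manifolds, Lecture Notes in Math. \textbf{1339}, Springer, 1988.
\bibitem{FP} M. Fortier Bourque and B. Petri, \emph{Linear programming bounds for hyperbolic surfaces}, preprint, 2023.
\bibitem{HMT} W. Hide, D. Macera, and J. Thomas, \emph{Spectral gap with polynomial rate for Weil--Petersson random surfaces}, arXiv:2508.14874.
\bibitem{HM} W. Hide and M. Magee, \emph{Near optimal spectral gaps for hyperbolic surfaces}, Ann. of Math. \textbf{198} (2023).
\bibitem{HMY} J. Huang, T. McKenzie, and H.-T. Yau, \emph{Ramanujan property and edge universality of random regular graphs}, preprint, 2024.
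\bibitem{Hu} H. Huber, \emph{\"Uber den ersten Eigenwert des Laplace-Operators auf kompakten Riemannschen Fl\"achen}, Comment. Math. Helv. \textbf{49} (1974).
\bibitem{MSS} A. Marcus, D. Spielman, and N. Srivastava, \emph{Interlacing families I: Bipartite Ramanujan graphs of all degrees}, Ann. of Math. \textbf{182} (2015).
\bibitem{O} OpenAI, \emph{Deterministic nonbipartite Ramanujan graphs in every fixed degree}, preprint, 2026.
\bibitem{R} \emph{Ramanujan hyperbolic surfaces of large genus}, arXiv:2612.50608.
\bibitem{T} J. Tropp, \emph{Freedman's inequality for matrix martingales}, Electron. Commun. Probab. \textbf{16} (2011).
\end{thebibliography}

\end{document}
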